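\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\textsc{Cost}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tO}{\widetilde{O}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}

\title{A deterministic $O(n\log n)$ time approximation scheme\\ for geometric transportation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $n$ points in $\R^d$ with real supplies that sum to zero, the geometric transportation problem asks for the cheapest way to ship all supply from the positive points to the negative ones, where each unit pays the Euclidean distance it travels.

For constant $d$, we give a deterministic $(1+\eps)$-approximation algorithm that runs in $O(n\log n+n\eps^{-\gamma}\log^{O(d)}(1/\eps))$ time, where $\gamma=\min\{(d+3)/2,\,(d+10)/4\}$. The bound holds for arbitrary supplies and spread, and for fixed $\eps$ it is optimal in the algebraic computation tree model. The best previous bounds were $O(n\eps^{-(d+2)}\log^5 n\log\log n)$ in general and $O(n\eps^{-2d-5}\log n\,(\log\log n)^{2d+5})$ for a randomized algorithm on inputs of polynomial spread. If a quadtree-like hierarchy on the points is given, an approximately optimal map can be found in time linear in $n$.
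\end{abstract}

\section{Introduction}\label{sec:intro}

Fix a dimension $d$. An instance of the \emph{geometric transportation problem} consists of a set $P\subset\R^d$ of $n$ points and real \emph{supplies} $\mu:P\to\R$ that sum to zero. A \emph{transportation map} $\tau$ gives a non-negative amount to each pair $(p,q)$ with $\mu(p)>0>\mu(q)$, so that the amounts involving any point $p$ add up to $|\mu(p)|$. Its \emph{cost} is $\sum\tau(p,q)\,|pq|$, where $|pq|$ is the Euclidean distance. The least possible cost, $\cost(P,\mu)$, is known as the earth mover's distance or $1$-Wasserstein distance. When all supplies are $\pm1$ and $\tau$ must be integral, the problem is \emph{geometric bipartite matching}.

Orlin's minimum cost flow algorithm~\cite{orlin} solves the problem exactly in $O(n^3\log n)$ time, and Agarwal \emph{et al.}~\cite{afpvx} bring this down to nearly quadratic time in the plane. Approximation is much faster. Indyk~\cite{indyk} estimates the cost of a matching within a constant factor in near-linear time, and Raghvendra and Agarwal~\cite{ra} find a $(1+\eps)$-approximate matching in near-linear time. The latter result was later derandomized~\cite{acrx} and sped up~\cite{arss}.

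For general supplies, Khesin, Nikolov, and Paramonov~\cite{knp} apply Sherman's preconditioning framework~\cite{sherman} to a graph built from a randomly shifted quadtree. Their running time depends on the \emph{spread} of $P$, the ratio of its largest and smallest distances. Fox and Lu~\cite{fl1} remove that dependence and obtain a randomized $n\eps^{-O(d)}\log^{O(d)}n$ time algorithm. They later gave a deterministic algorithm running in $O(n\eps^{-(d+2)}\log^5n\log\log n)$ time~\cite{fl2}. Agarwal, Raghvendra, Shirzadian, and Yao~\cite{arsy} achieve $O(n\eps^{-2d-5}\log n\,(\log\log n)^{2d+5})$ time with a Monte Carlo algorithm, provided the spread is polynomial. One can also run Fox's $O(\eps^{-2}m\log^{O(1)}n)$ time transshipment algorithm~\cite{fox} on a Steiner spanner of Le and Solomon~\cite{ls}, which has $m\approx n\eps^{-(d-1)/2}$ edges.

None of these algorithms runs in $O(n\log n)$ time for fixed $\eps$. The flow-based ones begin with a crude approximation whose quality degrades with $n$. They then \emph{boost} it~\cite{sherman,becker,zuzic}, and the number of boosting iterations carries a factor of $\log n$ even if the crude approximation is within a constant of optimal.

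\subsection{Our results and approach}

We remove both losses and also lower the power of $1/\eps$. Throughout, $0<\eps\le1$ and
\[
\gamma=\min\Bigl\{\frac{d+3}{2},\ \frac{d+10}{4}\Bigr\}.
\]

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given $n$ points $P\subset\R^d$ and real supplies $\mu$, returns a transportation map of cost at most $(1+\eps)\cdot\cost(P,\mu)$ in
\[
O\bigl(n\log n+n\eps^{-\gamma}\log^{O(d)}(1/\eps)\bigr)
\]
time. The map has at most $n-1$ non-zero entries, and it is integral if the supplies are.
\end{theorem}

In particular, the bound applies to geometric bipartite matching. The $n\log n$ term pays only for building a hierarchy on $P$, which we call a packing tree, and for the guarantees in the last sentence of the theorem.

\begin{theorem}\label{thm:linear}
Given a packing tree for $P\subset\R^d$, a transportation map of cost at most $(1+\eps)\cdot\cost(P,\mu)$ can be computed deterministically in $O(n\eps^{-\gamma}\log^{O(d)}(1/\eps))$ time. This bound includes building the tree if the coordinates are machine integers of magnitude $n^{O(1)}$. In a metric space of constant doubling dimension $\dim$, such a map can be computed in $O(n\log n)+n(2/\eps)^{O(\dim)}$ expected time.
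\end{theorem}

For real inputs, a routine use of Ben-Or's theorem shows that the $n\log n$ term is necessary.

\begin{theorem}\label{thm:lower}
In the algebraic computation tree model, finding a transportation map within any prescribed factor of optimal takes $\Omega(n\log n)$ time, even for $d=1$ and supplies $\pm1$.
\end{theorem}

We do not know whether the exponent $\gamma$ is optimal. Its growth rate $d/4$ matches that of Chan's bound for approximate bichromatic closest pair~\cite{chan}. For $d>12$, it is smaller than the exponent in the \emph{size} of the Steiner spanners above. For smaller $d$ and polynomially bounded data, running an almost-linear time flow algorithm~\cite{chen} on such a spanner gives a smaller power of $1/\eps$, with a worse dependence on $n$.

Our algorithm works with the dual problem, which is to maximize $\ip{\phi}{\mu}$ over $1$-Lipschitz potentials $\phi$. We choose one point in every $r$ as a \emph{landmark}. A partition of unity splits any instance into a coarse instance on the landmarks and many local instances of size $O(r)$. Solving these gives a potential that is $O(1)$-Lipschitz everywhere and almost $1$-Lipschitz on the landmarks. Splitting into coarse and local instances also appears in~\cite{indyk,arsy}. We use Whitney's construction~\cite{whitney} (see also~\cite{ln,fk}) in place of random shifts.

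The main new step is a way to boost this procedure with a number of iterations that does not depend on $n$. Constraints between points that are far apart, compared with their distances to the landmarks, already hold approximately. The other constraints are local, and we penalize their violation in proportion to the local cost of a crude solution. Some violations survive, but only where little cost is at stake, so we can repair them by Lipschitz extension. The number of iterations is about $\eps^{-2}$ times a power of $\log(r/\eps)$. For $r\approx\eps^{-3}$, the coarse instances from \emph{all} iterations together are much smaller than the input, and recursion gives linear time. Recursions of this shape are familiar from multigrid methods and from Peng's maximum flow algorithm~\cite{peng}.

We then run the boosting procedure once more, with the linear time algorithm as a subroutine and without listing the constraints. In low dimensions we factor the penalties through Steiner points placed as in~\cite{ls}. In higher dimensions we make them Chebyshev polynomials and evaluate them with a technique of Chan~\cite{chan}. Beretta \emph{et al.}~\cite{bcjw} also simulate boosting implicitly, by different means, when the dimension is not constant.

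We use the real RAM with arithmetic, square roots, and comparisons, along with $O(\log(n/\eps))$-bit integers for indexing. Theorem~\ref{thm:main} does not need the floor function. Section~\ref{sec:split} splits an instance into coarse and local ones. Section~\ref{sec:boost} finds a flow in linear time, and Section~\ref{sec:fast} improves the dependence on $\eps$. Section~\ref{sec:recover} turns the flow into a map, and Section~\ref{sec:lower} proves the lower bound.

\section{Reduction to coarse and local instances}\label{sec:split}

In this section and the next, $X$ is any metric space with $n$ points. A \emph{flow} $f$ is a list of directed edges $(x,y)$ with real amounts, where a negative amount means flow in the opposite direction. Its \emph{divergence} $\partial f(x)$ is the net amount leaving $x$, and its cost is $\|f\|=\sum|f_{(x,y)}|\,|xy|$. By the triangle inequality, the cheapest flow with divergence $\mu$ costs $\cost(X,\mu)$. Every $\lambda$-Lipschitz function $\phi:X\to\R$ satisfies
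\begin{equation}\label{eq:dual}
\ip{\phi}{\partial f}=\sum f_{(x,y)}\bigl(\phi(x)-\phi(y)\bigr)\le\lambda\|f\|.
\end{equation}
A \emph{$\lambda$-solution} for $\mu$ is a flow $f$ with $\partial f=\mu$ together with a $\lambda$-Lipschitz $\phi$ such that $\|f\|\le\ip{\phi}{\mu}$. By~\eqref{eq:dual}, such a flow costs at most $\lambda\cdot\cost(X,\mu)$. Orlin's algorithm~\cite{orlin} finds a $1$-solution in $O(n^4)$ time. We will often use that a $\lambda$-Lipschitz function $\phi$ on $U\subseteq X$ has the $\lambda$-Lipschitz extension $x\mapsto\min_{y\in U}(\phi(y)+\lambda|xy|)$.

\subsection{Packing trees and well-separated pairs}

Consider a full binary tree whose leaves are the points of $X$. We identify each node $u$ with the set of points below it and write $\bar u$ for its parent. Each node has a representative $x_u\in u$ and a size $\Delta_u$ with $\operatorname{diam}(u)\le\Delta_u\le\Delta_{\bar u}$. Leaves have size $0$, and $\Delta_{\bar u}=\infty$ for the root. We call the tree a \emph{packing tree} if, for constants $C_0$ and $d$, the following holds.
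\begin{itemize}
\item[(P)] For $R\ge\lambda>0$, a ball of radius $R$ meets at most $C_0(R/\lambda)^d$ members of any family of pairwise disjoint nodes $u$ with $\Delta_{\bar u}\ge\lambda$.
\end{itemize}
Standard constructions give packing trees; see Appendix~\ref{app:trees}. From here on, constants may depend on $C_0$ and $d$ only, and $\delta>0$ is an accuracy parameter smaller than a suitable constant.

Disjointness can be traded for a bound on size.
\begin{itemize}
\item[(P$'$)] For $R\ge\lambda>0$, a ball of radius $R$ meets $O((R/\lambda)^d)$ nodes with $\Delta_u\le R$ and $\Delta_{\bar u}\ge\lambda$.
\end{itemize}
Indeed, take all nodes with $\Delta_{\bar u}\ge\lambda$ inside the concentric ball of radius $2R$. Those with $\Delta_u<\lambda$ are pairwise disjoint, and each of the others has both children in the family. So (P) bounds at least half of them.

A subset $Y\subseteq X$ inherits a tree, formed by $Y$ and its lowest common ancestors with their sizes unchanged. It satisfies (P) with the same constants. To see this, replace each node by the original child of its new parent that contains it; disjoint nodes stay disjoint. After $O(n)$ preprocessing~\cite{ht}, we can build this tree in $O(|Y|)$ time from a list of $Y$ in leaf order.

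We recall the well-separated pair decomposition of Callahan and Kosaraju~\cite{ck}. Fix $s\ge4$, and \emph{visit} every pair of siblings. To visit $\pi=\{u,v\}$ with $\Delta_u\ge\Delta_v$, let $L_\pi=|x_ux_v|$. If $\Delta_u\le L_\pi/s$, output $\pi$. Otherwise \emph{split} $u$, and visit $\{u',v\}$ for both children $u'$ of $u$. Any two points are separated by exactly one output pair. We write $x\in\pi$ for $x\in u\cup v$.

\begin{lemma}\label{lm:pairs}
Each node is split $O(s^d)$ times, so the procedure takes $O(ns^d)$ time. If $s$ is constant, then for every $\lambda$, each point lies in $O(1)$ output pairs with $L_\pi\in[\lambda,2\lambda]$.
\end{lemma}
\begin{proof}
By induction, every visited pair has $\max\{\Delta_u,\Delta_v\}\le\min\{\Delta_{\bar u},\Delta_{\bar v}\}$. When $u$ is split against $v$, we therefore have $\Delta_v\le\Delta_u\le\Delta_{\bar v}$ and $|x_ux_v|<s\Delta_u$. By (P$'$), there are $O(s^d)$ such nodes $v$. The same inequalities show that every output pair has $L_\pi\le(s+1)\min\{\Delta_{\bar u},\Delta_{\bar v}\}$. The second claim now follows from (P$'$) too.
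\end{proof}

\begin{lemma}\label{lm:envelope}
Let $\phi$ be $\lambda$-Lipschitz on a non-empty set $U\subseteq X$, and let $0<\alpha\le1$. In $O(n\alpha^{-d})$ time we can find for every $x\in X$ a point $y(x)\in U$, equal to $x$ if $x\in U$, such that
\[
\phi(y(x))+\lambda|x\,y(x)|\le\min_{y\in U}\bigl(\phi(y)+(1+\alpha)\lambda|xy|\bigr).
\]
\end{lemma}
\begin{proof}
Take $s=7/\alpha$, and pick $y_v\in v\cap U$ for each node $v$ that meets $U$. For each output pair $\{u,v\}$, in both orders, offer $y_v$ to $u$ with key $\phi(y_v)+\lambda(1+2/s)L_\pi$. In one pass down the tree, each $x\notin U$ takes the best offer made to a node containing it. That key is at least $\phi(y(x))+\lambda|x\,y(x)|$. For any $y\in U$, the pair separating $x$ from $y$ offers a key of at most $\phi(y)+\lambda\frac{s+3}{s-2}|xy|\le\phi(y)+(1+\alpha)\lambda|xy|$.
\end{proof}

\subsection{Landmarks and patches}

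Fix an integer $r\ge2$. The set $S$ of \emph{landmarks} consists of the leaves in positions $1,r+1,2r+1,\dots$, so either $|S|=1$ or $|S|\le2n/r$. Let $\rho(x)$ be the distance from $x$ to $S$. Lemma~\ref{lm:envelope} with $\phi=0$ and $\lambda=\alpha=1$ gives each point a landmark at distance $\tilde\rho(x)\in[\rho(x),2\rho(x)]$. Observe that
\begin{equation}\label{eq:ball}
\text{at most $O(r)$ points lie within distance $\rho(x)/2$ of $x$.}
\end{equation}
Indeed, for $x\notin S$, this ball meets $O(1)$ maximal nodes of size at most $\rho(x)/4$. None of them contains a landmark, so each has fewer than $r$ points.

\begin{lemma}\label{lm:patches}
In $O(n)$ time we can find sets $Q\subseteq X\setminus S$, called \emph{patches}, each with a landmark $y_Q$, a radius $\rho_Q$, and a function $\theta_Q\ge0$ that vanishes outside $Q$, with these properties.
\begin{enumerate}
\item Each patch has $O(r)$ points, each point is in $O(1)$ patches, and $\sum_Q\theta_Q=1$ on $X\setminus S$.
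\item If $x\in Q$, then $\rho(x)=\Theta(\rho_Q)$ and $|xy_Q|=O(\rho_Q)$.
\item For all $x,y\in X$, we have $\sum_Q\rho_Q|\theta_Q(x)-\theta_Q(y)|=O(|xy|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{core} is a maximal node $u$ with $x_u\notin S$ and $\Delta_u\le\tilde\rho(x_u)/32$. The cores partition $X\setminus S$. Maximality gives $32\Delta_{\bar u}\ge\rho(x_{\bar u})\ge\rho(x_u)-\Delta_{\bar u}$, so $\Delta_{\bar u}\ge\rho(x_u)/33$. By (P), only $O(1)$ core representatives lie within distance $\rho(x_u)/2$ of $x_u$.

For each core $u$, let $h_u(x)=\max\{0,\tilde\rho(x_u)/16-|xx_u|\}$. Its patch is $Q=\{x:h_u(x)>0\}$, with $\rho_Q=\tilde\rho(x_u)$, and $y_Q$ is the landmark found for $x_u$. The patch contains $u$ and lies within distance $\rho(x_u)/8$ of $x_u$. This gives Property~2 and, by~\eqref{eq:ball}, $|Q|=O(r)$.

Call cores $u$ and $v$ \emph{adjacent} if $|x_ux_v|\le(\tilde\rho(x_u)+\tilde\rho(x_v))/16$. Since $\rho$ is $1$-Lipschitz, this implies $|x_ux_v|\le\frac27\rho(x_u)$. So each core has $O(1)$ adjacent cores. A point of $u$ can only belong to the patches of $u$ and its adjacent cores, so it is in $O(1)$ patches. To find the adjacencies, apply Lemma~\ref{lm:pairs} with $s=4$ to the core representatives. The pair separating adjacent $x_u$ and $x_v$ lies within distance $\frac32|x_ux_v|<\rho(x_u)/2$ of $x_u$. It therefore suffices to inspect the pairs whose number of points is at most a fixed constant.

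Let $H=\sum_uh_u$, and set $\theta_Q=h_u/H$ off $S$ and $\theta_Q=0$ on $S$. The function $H$ is $O(1)$-Lipschitz, because $O(1)$ terms are non-zero at each point. The term of $x$'s own core shows $H(x)\ge\Omega(\rho(x))$. For $x\in Q$ and any $y$,
\[
\theta_Q(x)-\theta_Q(y)=\frac{h_u(x)-h_u(y)}{H(x)}+\theta_Q(y)\frac{H(y)-H(x)}{H(x)},
\]
which has absolute value $O(|xy|/\rho_Q)$. Summing over the $O(1)$ patches that contain $x$ or $y$ gives Property~3.
\end{proof}

Patches let us glue functions together while almost keeping their Lipschitz constant.

\begin{lemma}\label{lm:glue}
Let $\psi:X\to\R$ and $\psi_Q:Q\to\R$ be $\lambda$-Lipschitz, with $|\psi_Q-\psi|\le\alpha\rho_Q$ on each patch $Q$. The function $\Psi$ that equals $\psi$ on $S$ and $\sum_Q\theta_Q\psi_Q$ elsewhere is $(\lambda+O(\alpha))$-Lipschitz.
\end{lemma}
\begin{proof}
Extend each $\psi_Q$ to $X$ and clamp it between $\psi-\alpha\rho_Q$ and $\psi+\alpha\rho_Q$. It stays $\lambda$-Lipschitz and does not change on $Q$. With $e_Q=\psi_Q-\psi$ we have $\Psi=\psi+\sum_Q\theta_Qe_Q$, so
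\[
\Psi(x)-\Psi(y)=\Bigl[\psi(x)-\psi(y)+\sum_Q\theta_Q(x)\bigl(e_Q(x)-e_Q(y)\bigr)\Bigr]+\sum_Q\bigl(\theta_Q(x)-\theta_Q(y)\bigr)e_Q(y).
\]
The bracket is a convex combination of $\psi(x)-\psi(y)$ and the values $\psi_Q(x)-\psi_Q(y)$. The last sum is $O(\alpha|xy|)$ by Property~3.
\end{proof}

\begin{lemma}\label{lm:extend}
Let $S\subseteq U\subseteq X$, and let $\phi$ be $\lambda$-Lipschitz on $U$ with $1\le\lambda\le2$. We can compute a $(\lambda+O(\delta))$-Lipschitz extension of $\phi$ to $X$ in $O(n(r+\delta^{-2d}))$ time.
\end{lemma}
\begin{proof}
Let $\lambda'=\lambda+\delta$ and $\psi(x)=\min_{y\in U}(\phi(y)+\lambda'|xy|)$. Comparing a minimizer $y$ with the landmark nearest to $x$ shows $\delta|xy|\le(\lambda+\lambda')\rho(x)$. Lemma~\ref{lm:envelope} with $\lambda'$ and $\alpha=\delta^2$ therefore gives values $\tilde\psi(x)=\phi(y(x))+\lambda'|x\,y(x)|$ with $\psi\le\tilde\psi\le\psi+O(\delta\rho)$, and $\psi=\tilde\psi=\phi$ on $U$. For $x\in Q$, compute $\psi_Q(x)=\min_{x'\in Q}(\tilde\psi(x')+\lambda'|xx'|)$, in $O(nr)$ time overall. Each $\psi_Q$ is $\lambda'$-Lipschitz and lies between $\psi$ and $\tilde\psi$. Now apply Lemma~\ref{lm:glue}.
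\end{proof}

\subsection{Splitting an instance}

Let $\nu$ be any supply function on $X$. The \emph{local instance} $\nu_Q$ on $Q\cup\{y_Q\}$ has supply $\theta_Q(x)\nu(x)$ at each $x\in Q$, and the supply at $y_Q$ makes the total zero. The \emph{coarse instance} $\nu_S=\nu-\sum_Q\nu_Q$ is supported on $S$. For a constant $W\ge2$ fixed by the next lemma, call a function \emph{admissible} if it is $W$-Lipschitz on $X$ and $(1+\delta)$-Lipschitz on $S$. The admissible functions form a convex set.

\begin{lemma}\label{lm:oracle}
Given $2$-solutions for the local instances and a $(1+\delta)$-solution for the coarse instance, we can find in $O(n)$ time a flow $g$ and an admissible $\zeta$ with $\partial g=\nu$ and $\|g\|\le\ip{\zeta}{\nu}$.
\end{lemma}
\begin{proof}
Let $g$ be the concatenation of the given flows, and let $\psi$ be the coarse potential. For the analysis only, extend $\psi$ to a $2$-Lipschitz function on $X$. Add a constant to each local potential $\psi_Q$ so that $\psi_Q(y_Q)=\psi(y_Q)$. Then $|\psi_Q(x)-\psi(x)|\le4|xy_Q|=O(\rho_Q)$ on $Q$, so the function $\zeta$ given by Lemma~\ref{lm:glue} is $O(1)$-Lipschitz. It equals $\psi$ on $S$. Finally, $\ip{\zeta}{\nu}=\ip{\psi}{\nu_S}+\sum_Q\ip{\psi_Q}{\nu_Q}\ge\|g\|$, because the terms at each $y_Q$ cancel.
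\end{proof}

We refer to this procedure, including the solution of the smaller instances, as the \emph{oracle}.

\section{Approximating the minimum cost flow in linear time}\label{sec:boost}

Fix supplies $\mu\ne0$, and let $\OPT=\cost(X,\mu)$. We now use the oracle to find a $(1+O(\delta))$-solution.

\subsection{Penalizing local constraints}

From here on, a \emph{pair} is an output pair for $s=16W$. For a pair $\pi=\{u,v\}$, let $A_\pi$ consist of the representatives of the maximal nodes inside $u$ of size at most $\delta L_\pi$. Define $B_\pi$ in the same way from $v$. Each point of $\pi$ is within $\delta L_\pi$ of one of these \emph{net points} on its own side. The \emph{edges} of $\pi$ are the members of $A_\pi\times B_\pi$. Their lengths lie between $\frac78L_\pi$ and $\frac98L_\pi$.

Let $k_\pi=|A_\pi|+|B_\pi|$. By (P), $k_\pi=O(\delta^{-d})$. A node $z$ other than $u$ and $v$ supplies a net point only if $\Delta_{\bar z}\le L_\pi\le\Delta_{\bar z}/\delta$. So by Lemma~\ref{lm:pairs},
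\begin{equation}\label{eq:nets}
\sum_\pi k_\pi=O(n\log(1/\delta)).
\end{equation}

Call the oracle on $\mu$ to get a flow $g_0$ of cost at most $W\cdot\OPT$. Let $w(x)$ be the total cost of the edges of $g_0$ incident to $x$. Using subtree sums, compute for every pair
\[
w_\pi=\min\Bigl\{\sum_{x\in\pi}w(x),\ \sum_{x\in\pi}w(x)\frac{\tilde\rho(x)}{L_\pi}\Bigr\}
\qquad\text{and}\qquad
\kappa_\pi=\frac{\delta\,w_\pi}{r\,k_\pi^4}.
\]

\begin{lemma}\label{lm:weights}
We have $\sum_\pi w_\pi=O(r\cdot\OPT)$, and hence $\sum_\pi\kappa_\pi k_\pi^4=O(\delta\cdot\OPT)$.
\end{lemma}
\begin{proof}
Suppose $\pi$ has a point with $\rho\ge6L_\pi$. Its diameter is at most $2L_\pi$, so for every $x\in\pi$ it lies within distance $\rho(x)/2$ of $x$. The far sides of the pairs containing $x$ are disjoint, so by~\eqref{eq:ball} each point is in $O(r)$ pairs of this kind. Use the first term of the minimum for them. Every other pair containing $x$ has $L_\pi>\rho(x)/6$, so the ratios $\tilde\rho(x)/L_\pi$ sum to $O(1)$ by Lemma~\ref{lm:pairs}. Use the second term for those pairs. Finally, $\sum_xw(x)=O(\OPT)$.
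\end{proof}

We drop the subscript $\pi$ when the pair is clear. Each edge $e=(a,b)$ receives a \emph{penalty} $F_e:\R\to\R$. We need the following properties for some \emph{step size} $\eta\le\delta$.
\begin{itemize}
\item[(F1)] $F_e$ is even, convex, and differentiable, with $F_e(0)=0$ and $F_e(|ab|)\le\kappa$.
\item[(F2)] $F_e(|ab|+2\delta L)\ge w_\pi/\delta^2$.
\item[(F3)] If $|t|=O(L)$ and $|t'-t|=O(\eta L)$, then $|F_e'(t')-F_e'(t)|=O(\delta|F_e'(t)|+\kappa/L)$.
\end{itemize}

Here is one choice. The Chebyshev polynomial $T_D$ satisfies $|T_D|\le1$ on $[-1,1]$ and $T_D(\cosh\vartheta)=\cosh(D\vartheta)$. Let $h(\sigma)=T_D(1+\sigma)$ for $\sigma\ge0$, and $h(\sigma)=1$ for $\sigma<0$. Then $h$ is non-decreasing, and $h(\delta)\ge\frac12(1+\sqrt{2\delta})^D$. Choose a power of two $D=\Theta(\delta^{-1/2}\log(r/\delta))$ such that $h(\delta)\ge2rk_\pi^4/\delta^4$ for all pairs. The \emph{Chebyshev penalties} are defined by $F_e(0)=0$ and
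\[
F_e'(t)=\frac{\kappa t}{L^2}\,h(\sigma_e(t)),\qquad\text{where}\quad\sigma_e(t)=\frac{t^2-|ab|^2}{L^2}.
\]
The rule $T_{2j}=2T_j^2-1$ evaluates $F_e'$ in $O(\log D)$ time.

\begin{lemma}\label{lm:cheb}
The Chebyshev penalties satisfy (F1)--(F3) with $\eta=\delta/D^2$.
\end{lemma}
\begin{proof}
The function $F_e'$ is odd and non-decreasing, and $F_e(|ab|)=\kappa|ab|^2/(2L^2)$, giving (F1). For $t\ge|ab|+\delta L$ we have $\sigma_e(t)\ge\delta$ and $F_e'(t)\ge\kappa h(\delta)/(2L)$. Integrating over an interval of length $\delta L$ gives (F2).

At $1+\sigma=\cosh\vartheta$, the derivative of $\ln h$ is $D\tanh(D\vartheta)/\sinh\vartheta\le D^2$. Changing $\sigma$ by $O(\eta)$ therefore changes $h$ by a factor of $1\pm O(\delta)$. In the setting of (F3), it follows that $|F_e'(t')-F_e'(t)|=O(\delta|F_e'(t)|+\eta\kappa h(\sigma_e(t))/L)$. Either $h(\sigma_e(t))=1$, or $|t|>|ab|$ and the second term is $O(\eta|F_e'(t)|)$.
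\end{proof}

For a potential $\phi$ and an edge $e=(a,b)$, let $t_e=\phi(a)-\phi(b)$. Define
\[
\Pi(\phi)=\sum_eF_e(t_e)\qquad\text{and}\qquad J(\phi)=\ip{\phi}{\mu}-\Pi(\phi).
\]
The penalties are too weak to force $\phi$ to be nearly $1$-Lipschitz. However, they are strong enough that its violations gain almost nothing.

\begin{lemma}\label{lm:repair}
If $\phi$ is admissible and $J(\phi)\ge0$, then in $O(n(r+\delta^{-2d}))$ time we can find a $(1+O(\delta))$-Lipschitz $\phi^*$ with $\ip{\phi^*}{\mu}\ge\ip{\phi}{\mu}-O(\delta\cdot\OPT)$. In particular, $\ip{\phi}{\mu}\le(1+O(\delta))\OPT$.
\end{lemma}
\begin{proof}
Call a pair \emph{bad} if it has an edge with $|t_e|>|ab|+2\delta L$. Since $\Pi(\phi)\le\ip{\phi}{\mu}\le W\cdot\OPT$, property (F2) shows that the bad pairs have total weight $\sum w_\pi\le\delta^2W\cdot\OPT$. Discard each point $x$ that lies in a bad pair with $\tilde\rho(x)>\delta L_\pi$. One scan of the edges and one pass down the tree find these points. The remaining set $U$ contains $S$. By the definition of $w_\pi$, the points discarded by $\pi$ have total weight at most $w_\pi/\delta$. Hence $\sum_{x\notin U}w(x)\le\delta W\cdot\OPT$.

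Let $x,y\in U$ be separated by $\pi$. If $\pi$ is not bad, move $x$ and $y$ to their net points. If $\pi$ is bad, move them to their landmarks. In both cases each point moves by at most $\delta L$, and the new points $x',y'$ satisfy $|\phi(x')-\phi(y')|\le|x'y'|+O(\delta L)$. Since $\phi$ is $W$-Lipschitz and $|xy|=\Theta(L)$, we conclude that $\phi$ is $(1+O(\delta))$-Lipschitz on $U$.

Let $\phi^*$ be the extension of $\phi|_U$ given by Lemma~\ref{lm:extend}. Then $\phi-\phi^*$ is $O(1)$-Lipschitz and vanishes on $U$. So only edges of $g_0$ with an endpoint outside $U$ contribute to $\ip{\phi-\phi^*}{\mu}=\ip{\phi-\phi^*}{\partial g_0}$, and they contribute $O(\sum_{x\notin U}w(x))=O(\delta\cdot\OPT)$.
\end{proof}

\subsection{The boosting procedure}

Let $f^\phi$ be the flow that sends $F_e'(t_e)$ along each edge $e$. The gradient of $J$ at $\phi$ is $\mu-\partial f^\phi$. Call a flow $f$ on the same edges \emph{accurate} for $\phi$ if
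\[
|f_e-F_e'(t_e)|=O\bigl(\delta|F_e'(t_e)|+\kappa/L\bigr)\quad\text{for every }e.
\]
We increase $J$ by steps in the style of Frank and Wolfe~\cite{fw}. Let $I=\lceil\eta^{-1}\log_2(1/\delta)\rceil$. Start with $\phi=0$ and repeat the following $2I$ times.
\begin{enumerate}
\item Compute the divergence $\partial f$ of a flow $f$ that is accurate for $\phi$.
\item Call the oracle on $\mu-\partial f$ to get $g$ and $\zeta$. Record the value $V=\|g\|+\ip{\phi}{\partial f}$.
\item Replace $\phi$ by $\phi^+=\phi+\eta(\zeta-\phi)$.
\end{enumerate}
The potential stays admissible, and $f+g$ always has divergence $\mu$. The \emph{best iteration} is the one with the smallest $V$.

\begin{lemma}\label{lm:boost}
The final potential has $J(\phi)\ge(1-O(\delta))\OPT$. In the best iteration, both $V$ and $\|f\|+\|g\|$ are at most $(1+O(\delta))\OPT$.
\end{lemma}
\begin{proof}
Consider one iteration, and let $M=\|f\|+\|g\|\ge\OPT$. Accuracy and Lemma~\ref{lm:weights} give $\|f-f^\phi\|=O(\delta(\|f^\phi\|+\OPT))$. Hence $\|f^\phi\|=O(M)$ and $\|f-f^\phi\|=O(\delta M)$. By (F3), we also have $\|f-f^{\phi'}\|=O(\delta M)$ for every $\phi'$ on the segment from $\phi$ to $\phi^+$.

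By (F1), $t_eF_e'(t_e)\ge|ab|\,|F_e'(t_e)|+F_e(t_e)-\kappa$. Summing over the edges gives $\ip{\phi}{\partial f^\phi}\ge\|f^\phi\|+\Pi(\phi)-O(\delta\cdot\OPT)$. Passing from $f^\phi$ to $f$ by~\eqref{eq:dual}, we get
\begin{equation}\label{eq:V}
V\ge\Pi(\phi)+(1-O(\delta))M.
\end{equation}
By the mean value theorem, $J(\phi^+)-J(\phi)=\eta\ip{\zeta-\phi}{\mu-\partial f^{\phi'}}$ for some $\phi'$ on the segment. The function $\zeta-\phi$ is $2W$-Lipschitz, and the oracle guarantees $\ip{\zeta}{\mu-\partial f}\ge\|g\|$. Therefore
\begin{equation}\label{eq:step}
J(\phi^+)-J(\phi)\ge\eta\bigl(V-\ip{\phi}{\mu}-O(\delta M)\bigr).
\end{equation}
Substituting~\eqref{eq:V} into~\eqref{eq:step} and using $M\ge\OPT$,
\[
J(\phi^+)\ge(1-\eta)J(\phi)+\eta(1-O(\delta))\OPT.
\]
Since $J(0)=0$, we have $J\ge0$ throughout, and $J\ge(1-O(\delta))\OPT$ from iteration $I$ onward.

Lemma~\ref{lm:repair} now applies to every iterate and gives $J(\phi)\le\ip{\phi}{\mu}\le(1+O(\delta))\OPT$. So $J$ grows by $O(\delta\cdot\OPT)$ in total during the last $I\ge1/\eta$ iterations, and in one of them it grows by $O(\eta\delta\cdot\OPT)$. For that iteration, \eqref{eq:step} gives $V\le(1+O(\delta))\OPT+O(\delta M)$. By~\eqref{eq:V}, $M\le(1+O(\delta))V$ in every iteration. The remaining claims follow.
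\end{proof}

\subsection{The recursion}

Let $\chi=2d+12$.

\begin{lemma}\label{lm:solver}
Given a packing tree for $X$, we can compute a $(1+\eps)$-solution in $O(n\eps^{-\chi})$ time.
\end{lemma}
\begin{proof}
Run the boosting procedure with $r=\lceil\delta^{-3}\rceil$, the Chebyshev penalties, and $f=f^\phi$. Then $I=O(\delta^{-2}\log^3(1/\delta))$. Return $f+g$ from the best iteration. For the potential, apply Lemma~\ref{lm:repair} to the final $\phi$ and scale $\phi^*$ so that $\ip{\phi^*}{\mu}=\|f\|+\|g\|$. By Lemma~\ref{lm:boost}, this is a $(1+C\delta)$-solution for some constant $C\ge1$.

Inside the oracle, we solve the local instances exactly in $O(nr^3)$ total time. The coarse instance is trivial if $|S|=1$. Otherwise we solve it recursively with accuracy parameter $\delta/C$, which gives the required $(1+\delta)$-solution. Subsets inherit (P), so $C$ is the same at every level. Evaluating $f^\phi$ takes $O(n\delta^{-2d}\log D)$ time. The running time thus satisfies
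\[
t(n,\delta)\le O(n\delta^{-\chi})+O(I)\cdot t(|S|,\delta/C),
\]
where the last term is present only if $|S|\le2n/r$. Suppose inductively that $t(n',\delta')\le Kn'\delta'^{-\chi}$ for $n'<n$. Then the last term is at most $O(IC^\chi/r)\cdot Kn\delta^{-\chi}$. Since $I/r\to0$ as $\delta\to0$, this is at most $Kn\delta^{-\chi}/2$ for all $\delta$ below a constant. The induction closes if $K$ is a large enough constant.
\end{proof}

\section{Reducing the dependence on $\eps$}\label{sec:fast}

We return to $X\subset\R^d$, and write $\tO(\cdot)$ to hide factors of $\log^{O(d)}(1/\delta)$. It never hides factors of $\log n$. We run the boosting procedure with $r=\lceil\delta^{-\chi}\rceil$, and use Lemma~\ref{lm:solver} for both the local and the coarse instances. The oracle then takes $O(n)$ time and returns a flow with $O(n)$ edges.

It remains to handle each pair without listing its edges. Let $f_\pi$ denote the part of $f$ on the edges of $\pi$. We say that penalties satisfying (F1)--(F3) with $1/\eta=\tO(\delta^{-2})$ have \emph{overhead} $q$ if we can do the following for every pair and every admissible $\phi$.
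\begin{itemize}
\item[(a)] In $\tO(kq)$ time, compute $\partial f_\pi$ for an accurate flow $f_\pi$.
\item[(b)] In $\tO(kq\delta^{-2})$ time, list a flow $f'_\pi$ on $A\cup B$ with $\partial f'_\pi=\partial f_\pi$ and
\[
\|f'_\pi\|\le\ip{\phi}{\partial f_\pi}+O(\delta\|f_\pi\|+\kappa k^4).
\]
\end{itemize}
Both tasks are unaffected by adding a constant to $\phi$. We may thus assume $\phi(x_u)=0$, so that $|\phi|=O(L)$ on $\pi=\{u,v\}$. We also place the origin at $x_u$.

\subsection{Factoring through Steiner points}

\begin{lemma}\label{lm:steiner}
There are penalties with overhead $\delta^{-(d-1)/2}$.
\end{lemma}
\begin{proof}
Let $Z$ be a grid on the hyperplane bisecting $x_ux_v$, restricted to distance $L$ from the midpoint, with spacing a small constant times $\sqrt\delta L$. Then $|Z|=O(\delta^{-(d-1)/2})$. For an edge $e=(a,b)$, write $\ell_{ez}=|az|+|zb|\ge|ab|$. The segment $ab$ crosses the hyperplane at distance $\Omega(L)$ from both ends, and moving the crossing point by $\sigma$ lengthens it by $O(\sigma^2/L)$. So some $z\in Z$ has $\ell_{ez}\le|ab|+\delta L$. Define
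\[
F_e(t)=\frac{\kappa}{\beta|Z|}\sum_{z\in Z}\exp(-\beta\ell_{ez}/L)\bigl(\cosh(\beta t/L)-1\bigr),
\]
where $\beta$ is a large constant times $\delta^{-1}\log(1/\delta)$, and let $\eta=\delta/\beta$. Property (F1) is immediate. The best $z$ alone gives $F_e(|ab|+2\delta L)\ge\kappa\exp(\beta\delta)/(4\beta|Z|)$, which implies (F2). We have $F_e'(t)=c\sinh(\beta t/L)$ with $c\le\kappa/L$, so $c\cosh(\beta t/L)\le|F_e'(t)|+\kappa/L$. This implies (F3).

Write $F_e'(t_e)=\sum_z(f^+_{ez}-f^-_{ez})$, where
\[
f^\pm_{ez}=\frac{\kappa}{2L|Z|}\exp\bigl(\beta(\pm t_e-\ell_{ez})/L\bigr).
\]
For a fixed $z$ and sign, this is a factor depending on $a$ times a factor depending on $b$. Compute each factor to relative error $\delta$ by repeated squaring, in $O(\log(1/\delta))$ time, and let $f^\pm_{ez}$ now denote the resulting products. The bound on $c\cosh$ shows that the flow they define is accurate. The product form gives its divergence in $\tO(k|Z|)$ time, proving (a).

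For (b), fix $z$ and a sign. The amounts $f^\pm_{ez}$ form a flow in one direction between $A$ and $B$. Greedily find a flow in that direction with the same totals at every net point and at most $k$ edges. Its cost is at most $\sum_e\ell_{ez}f^\pm_{ez}$, because that sum depends only on those totals. In each term, either $\ell_{ez}\le\pm t_e$ or $f^\pm_{ez}=O(\kappa/(L|Z|))$. Summing over $z$ and both signs, the cost is at most $\sum_et_ef_e+O(\kappa k^2)=\ip{\phi}{\partial f_\pi}+O(\kappa k^2)$.
\end{proof}

\subsection{Evaluating the Chebyshev penalties}

For the Chebyshev penalties, $D=\tO(\delta^{-1/2})$. Let $N=\lceil1/\eta\rceil$. For each net point $x$, let $\hat x\in\Z^{d+1}$ be the vector $(N/L)(\phi(x),x)$ rounded to integers. Its entries are $O(N)$, so binary search finds them. For $z=(z_0,\dots,z_d)$, define the polynomial
\[
K(z)=T_D\Bigl(1+\frac{z_0^2-z_1^2-\dots-z_d^2}{N^2}\Bigr).
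\]
Let $q=\delta^{-(d+2)/4}$. We use the following data structure, which is described in Appendix~\ref{app:sums}.

\begin{lemma}\label{lm:sums}
Let $G$ be $K$ or $z_0K$. Starting from the empty set, we can maintain a set $Y$ of net points of a pair under insertions, deletions, and queries that return $\sum_{y\in Y}G(\hat x-\hat y)$ for a given net point $x$. Each operation takes $\tO(q)$ amortized time.
\end{lemma}

\begin{lemma}\label{lm:poly}
The Chebyshev penalties have overhead $\delta^{-(d+2)/4}$.
\end{lemma}
\begin{proof}
For $e=(a,b)$ and $z=\hat a-\hat b$, let $K_e=K(z)$ and $f_e=\kappa z_0K_e/(NL)$. We have $z_0L/N=t_e\pm O(\eta L)$. The argument of $T_D$ is $1+\hat\sigma$, where $\hat\sigma=\sigma_e(t_e)\pm O(\eta)\ge-2$. Hence $|K_e-h(\hat\sigma)|\le2$, and the calculation in Lemma~\ref{lm:cheb} shows that $f_\pi$ is accurate. Its divergence takes $O(k)$ operations of Lemma~\ref{lm:sums} with $G=z_0K$. This proves (a).

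For (b), call $e$ \emph{tight} if $K_e>1$ and \emph{heavy} if $K_e\ge3k^2$. Every edge has $K_e\ge-1$. The edges that are not heavy carry a total amount $\xi=O(\kappa k^4/L)$. A tight edge has $\hat\sigma>0$, so $|t_e|\ge|ab|-O(\delta L)\ge L/2$. Any two values $t_e$ in the pair differ by at most $2WL/s=L/8$. So after possibly exchanging $A$ and $B$, every tight edge has
\begin{equation}\label{eq:tight}
t_e\ge|ab|-O(\delta L)
\end{equation}
and carries its flow from $A$ to $B$.

Let $\nu=\partial f_\pi$, so $\|\nu\|_1=O(\|f_\pi\|/L)$. If $\nu=0$, return the empty flow. Otherwise, let $m_0=\delta\|\nu\|_1/k$. Make $\lfloor\nu(a)/m_0\rfloor$ copies of each $a\in A$ with $\nu(a)>0$, and $\lfloor-\nu(b)/m_0\rfloor$ copies of each $b\in B$ with $\nu(b)<0$. There are at most $k/\delta$ copies. The heavy edges carry at least $\|\nu\|_1/2-\xi$. Their load at the net points exceeds $m_0$ times the number of copies by at most $2\xi+km_0$ in total. Removing this excess shows that the copies have a fractional matching along heavy edges of size at least $(\|\nu\|_1/2-3\xi-\delta\|\nu\|_1)/m_0$.

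Below, we find a matching along \emph{tight} edges whose size is at least $1-\delta$ times this. Sending $m_0$ along each matched edge leaves an unmet divergence of $\ell_1$-norm $O(\xi+\delta\|\nu\|_1)$. We route it through one net point, at cost $O(L\xi+\delta L\|\nu\|_1)$. By~\eqref{eq:tight} and~\eqref{eq:dual}, the resulting flow costs at most $\ip{\phi}{\nu}+O(L\xi+\delta L\|\nu\|_1)$, as (b) requires.

\paragraph{Searching for a neighbor.}
To search a changing set $Y\subseteq B$, build a balanced binary tree over $B$. At each node, store the members of $Y$ below it using Lemma~\ref{lm:sums} with $G=K$. Given $a$, walk down from the root, always choosing the child with the larger sum. If $a$ has a heavy neighbor in $Y$, the sum at the root is at least $3k^2-k\ge2k$. The tree has depth less than $\log_2(2k)$, so the walk ends at a leaf with sum greater than $1$. Thus in $\tO(q)$ amortized time we either find a tight neighbor or learn that there is no heavy one.

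\paragraph{Finding the matching.}
We use an auction~\cite{bertsekas}. Let $H=\lceil1/\delta\rceil$. Each copy in $A$ has a \emph{level} and each copy in $B$ has a \emph{price}, all initially $0$. For each price, we keep a search structure on the points having a copy of that price. While some unmatched copy $a$ has level $j<H$, search at price $j$. If a tight neighbor $b$ is found, match $a$ to $b$, free the previous partner of $b$, and raise the price of $b$ to $j+1$. Otherwise raise the level of $a$ to $j+1$. There are $O(kH/\delta)$ steps, for $\tO(kq\delta^{-2})$ time in all.

At all times, the heavy neighbors of $a$ have price at least the level of $a$. So for $1\le j\le H$, the copies of level less than $j$ and the copies of price at least $j$ together cover all heavy edges. At the end, all these copies are matched. A matched copy's price is one more than its partner's level, so a matched edge has both ends in the cover only if that level is $j-1$. For some $j$, the cover is therefore at most $1+1/H$ times as large as the matching. Any cover is at least as large as any fractional matching.
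\end{proof}

We choose whichever penalties have the smaller overhead $q$, so that $q\delta^{-2}=\delta^{-\gamma}$.

\begin{lemma}\label{lm:flow}
Given a packing tree for $X\subset\R^d$, we can find a flow with divergence $\mu$ and cost at most $(1+O(\delta))\OPT$ in $\tO(n\delta^{-\gamma})$ time. It is the sum of a flow with $O(n)$ edges and one flow on $A_\pi\cup B_\pi$ for each pair $\pi$.
\end{lemma}
\begin{proof}
By (a) and~\eqref{eq:nets}, each of the $\tO(\delta^{-2})$ iterations takes $\tO(nq)$ time. Apply (b) to every pair in the best iteration, and return $g+\sum_\pi f'_\pi$. By Lemma~\ref{lm:weights}, its cost is at most $V+O(\delta\|f\|+\delta\cdot\OPT)$. Lemma~\ref{lm:boost} completes the proof.
\end{proof}

\section{Recovering a transportation map from the flow}\label{sec:recover}

Orient the edges of the flow so that all amounts are positive. Call a point \emph{settled} if it has no incoming edge or no outgoing edge. Once all points are settled, merging parallel edges by radix sort gives a transportation map.

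As in~\cite{knp,fl1}, we settle a point $x$ by shortcutting. While there are edges $(y,x)$ and $(x,z)$, move the smaller of their amounts onto a new edge $(y,z)$. Discard that edge if $y=z$, and delete edges that become empty. This takes time proportional to the degree of $x$. It preserves divergences, increases neither the cost nor the number of edges, and leaves settled points settled. A good processing order makes further data structures unnecessary.

\begin{lemma}\label{lm:settle}
In a flow with at most $m$ edges, where $m\ge n$, we can settle all but $n'$ points in $O(m+m\log(n/(n'+1)))$ time, for any $0\le n'<n$.
\end{lemma}
\begin{proof}
Keep the unprocessed points in buckets by degree, and always process one of minimum degree. When $j$ points remain, that degree is at most $2m/j$, so finding and settling the point takes $O(m/j)$ time. Sum over $j>n'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
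Use Lemma~\ref{lm:flow} to find a flow within a factor $1+\eps/3$ of optimal. Let $c=3^{\gamma+1}$. In time linear in the size of the flow, settle all points outside a set $Y$ of $\lfloor n/c\rfloor$ points. Let $f_Y$ be the part of the flow with both endpoints in $Y$. Replace it by a recursively computed $(1+\eps/3)$-approximate map for $(Y,\partial f_Y)$. The total cost is now within a factor $(1+\eps/3)^2\le1+\eps$ of optimal.

Next settle the points of $Y$ with $\partial f_Y\ge0$, and then the rest of $Y$. No two points in the same class are adjacent. This remains true during the two passes, because every in-neighbor of a point in the first class lies outside $Y$. So no degree changes within the class being processed, and each pass takes linear time.

Level $i$ of the recursion has at most $n/c^i$ points and accuracy $\eps/3^i$. Its time and the number of edges it creates are at most $3^{-i}(i+1)^{O(d)}$ times the claimed bound. Those edges take part in passes at $i+1$ levels, so the total converges.

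For integer coordinates, Appendix~\ref{app:trees} provides the tree in linear time. For doubling metrics, use the tree from Appendix~\ref{app:trees}, and use Lemma~\ref{lm:solver} and $\chi$ in place of Lemma~\ref{lm:flow} and $\gamma$.
\end{proof}

To obtain an integral map, we cancel cycles in the standard way (see~\cite{kp}).

\begin{lemma}\label{lm:forest}
A flow with $m$ edges on $n'$ points can be changed in $O(m\log n')$ time to one supported on a forest, without changing divergences, increasing the cost, or adding or reversing edges.
\end{lemma}
\begin{proof}
Insert the edges one at a time into a forest stored in dynamic trees~\cite{st}. When an edge closes an undirected cycle, push flow around the cycle in a direction that does not increase the cost. Lengths are positive, so some amount decreases. Stop when one reaches zero, and delete that edge. Each step needs $O(1)$ path sums, path minima, and path updates.
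\end{proof}

Applying this lemma to the whole flow would multiply $n\log n$ by a function of $\eps$. We avoid that by first cancelling cycles in small groups.

\begin{lemma}\label{lm:sparse}
In $\tO(n\delta^{-\gamma})$ time, the flow of Lemma~\ref{lm:flow} can be reduced to $O(n)$ edges without changing its divergence or increasing its cost.
\end{lemma}
\begin{proof}
Let $\ell=\lceil\delta^{-d}\rceil$. In linear time, partition the packing tree into $O(1+n/\ell)$ connected pieces, each with at most $\ell$ nodes and at most three tree edges leaving it~\cite{fred}. Group the pairs $\{u,v\}$ by the pieces containing $u$ and $v$.

In the procedure of Lemma~\ref{lm:pairs}, a new combination of two distinct pieces can arise only at a pair of siblings that includes the top node of a piece, or when a split produces such a top node. Each node is split $O(1)$ times, so there are $O(1+n/\ell)$ groups.

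Suppose $z$ supplies a net point on the side $u$ of a pair. Either $z$ is in the piece of $u$, or it is in the subtree of the top node $z'$ of a neighboring piece below $u$. In the second case, $\Delta_{\bar z}>\delta L\ge\delta\Delta_{z'}$, and by (P$'$) there are $O(\ell)$ such nodes for each $z'$. So each group involves $O(\min\{\ell,n\})$ points. Applying Lemma~\ref{lm:forest} within each group takes $O(\log(1/\delta))$ time per edge and leaves $O(n)$ edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Build a packing tree in $O(n\log n)$ time, and apply Lemmas~\ref{lm:flow} and~\ref{lm:sparse} with $\delta$ a small constant times $\eps$. The flow now has $O(n)$ edges. In $O(n\log n)$ time, settle every point by Lemma~\ref{lm:settle} and apply Lemma~\ref{lm:forest}. The result is a transportation map supported on a forest, so it has at most $n-1$ non-zero entries. The amount on each edge is the total supply on one side of that edge, so it is an integer if the supplies are.
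\end{proof}

\section{A matching lower bound}\label{sec:lower}

Ben-Or~\cite{benor} proves that an algebraic computation tree accepting a subset of $\R^m$ with $N$ connected components has depth $\Omega(\log N-m)$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $n=2m$. Put supply $+1$ at $1,\dots,m$ and supply $-1$ at $x_1,\dots,x_m$. Suppose an algorithm finds an $\alpha$-approximate map in $t$ steps, where $\alpha\ge1$ may depend on $n$. On any $x\in\R^m$, run it for at most $t$ steps, rejecting if it attempts an undefined operation. Accept if it outputs a transportation map of cost less than $1/4$. The test takes $O(t+m)$ steps in all.

In an accepted input, every $x_i$ is within $1/4$ of an integer. For every permutation $\sigma$, the input $x_i=\sigma(i)+1/(8\alpha m)$ has optimal cost at most $1/(8\alpha)$ and is accepted. These $m!$ inputs lie in different components of the accepted set, so $t=\Omega(n\log n)$.
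\end{proof}

\appendix
\section{Packing trees}\label{app:trees}

For $P\subset\R^d$, Callahan and Kosaraju~\cite{ck} build a \emph{fair split tree} in $O(n\log n)$ time. Let $\Delta_u$ be $\sqrt d$ times the longest side of the bounding box of $u$. Each node of their tree lies in an outer box, and the outer boxes of disjoint nodes have disjoint interiors. Every side of the outer box of $u$ is at least a third of the longest side of the bounding box of $\bar u$. So each node counted in (P) owns a cube of side $\Omega(\lambda)$ within distance $O(\lambda)$ of the ball, and (P) follows by comparing volumes.

For integer coordinates of magnitude $n^{O(1)}$, a compressed quadtree can be built in $O(n)$ time with word operations~\cite{chanwspd}. Let $\Delta_u$ be the diameter of the smallest quadtree cell containing $u$. Make the tree binary by replacing each internal node with a binary tree of nodes of the same size. Each node counted in (P) owns a child cell of its parent's cell that meets the ball, so the same volume argument applies.

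For a metric of constant doubling dimension $\dim$, Har-Peled and Mendel~\cite{hm} build a \emph{net-tree} in $O(n\log n)$ expected time, in a model that includes floors and logarithms. Its nodes have levels $l(u)$, with $l(u)=-\infty$ at the leaves. Node $u$ lies within distance $2.2\cdot11^{l(u)}$ of its representative, and it contains all points within distance $0.3\cdot11^{l(\bar u)-1}$ of that representative. Set $\Delta_u=4.4\cdot11^{l(u)}$ and make the tree binary as above. Inside each node counted in (P), choose a maximal node of size less than $\lambda$ that meets the ball. The chosen nodes are disjoint nodes of the original net-tree, and their representatives are $\Omega(\lambda)$ apart. Thus (P) holds with $d=O(\dim)$.

\section{Sums of Chebyshev polynomials}\label{app:sums}

We prove Lemma~\ref{lm:sums} by combining Chan's use of the Chinese remainder theorem and fast convolution~\cite{chan} with a buffer for updates.

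The polynomial $\widehat G=N^{2D}G$ has integer coefficients. Using $T_{2j}=2T_j^2-1$, we can evaluate it, exactly or modulo a prime, with $O(\log D)$ arithmetic operations. All arguments have entries of size $O(N)$, and $|Y|=O(\delta^{-d})$. So every sum $\sum_{y\in Y}\widehat G(\hat x-\hat y)$ is an integer of absolute value at most $2^m$, for some $m=O(D\log(1/\delta))$. The primes up to a suitable $O(m)$ have product greater than $2^{m+1}$, so the residues modulo these primes determine the sum. We precompute the Chinese remainder coefficients once for the whole run, in $\tO(m^2)$ time, and keep them in real registers. A sum is then recovered from its residues in $\tO(m)$ time, by one linear combination and a binary search for the multiple of the modulus to subtract.

For a prime $p$, the residue of the sum depends only on $\hat x\bmod p$. The table of all $p^{d+1}$ residues is the cyclic convolution over $\Z_p^{d+1}$ of $\widehat G\bmod p$ with the function counting the points of $Y$ in each residue class. Given these counts, the fast Fourier transform computes the table in $\tO(p^{d+1})$ time.

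We store the counts and tables for an earlier version of $Y$, along with a buffer of at most $R=\lceil m^{(d+2)/2}\rceil$ later updates. No tables are allocated until the buffer first fills. A query recovers the old sum from the tables and adds or subtracts one value of $\widehat G$ for each buffered update. This takes $\tO(m+R)=\tO(R)$ time. When the buffer fills, we apply its updates to the counts and recompute all tables, in $\tO(Rm+m^{d+2})=\tO(R^2)$ time. Each operation therefore takes $\tO(R)=\tO(\delta^{-(d+2)/4})$ amortized time.

\end{document}
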